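# Optimal Steiner Spanners by Stratification and Finite Neuron Curves

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study networks, with additional vertices allowed, that reproduce all distances between $n$ given points of $\mathbb R^d$ up to a factor $1+\varepsilon$. For $d\ge3$ it has been an open problem to determine how heavy such a network must be relative to a minimum spanning tree $\Gamma$. The known bounds on the ratio are $\Omega(\varepsilon^{-d/2})$ and, up to logarithms, $O(\varepsilon^{-(d+1)/2})$. We stratify the set of directions, and in each stratum we route the traffic along graphs of finite neuron functions, whose total length is controlled by a variance identity. For every $d\ge2$ this gives a network $G$ with
$$
\text{weight}(G)=O(\varepsilon^{-d/2})\,|\Gamma|,\qquad \text{edges}(G)=O(\varepsilon^{-(d-1)/2})\,n .
$$
Both orders are optimal, and one network attains them together. We also show that for points of unit density, whether worst-case or Poisson, the optimal weight per point has order $\varepsilon^{-(d^2-1)/(2d)}$. In the plane this answers a question of Aldous and Lando.

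## 1 Introduction

This paper concerns the design of geometric networks. We first state the problem, then review what is known about it, and finally describe our approach and results.

### 1.1 Model problem

Let $d\ge2$, let $S\subset\mathbb R^d$ consist of $n\ge2$ points, and let $0<\varepsilon\le1$. A *network* is a finite graph $G$ whose vertices are points of $\mathbb R^d$ and whose edges are straight segments. Write $e(G)$ for the number of edges, $w(G)$ for the sum of their lengths, and $d_G$ for the shortest-path distance. We call $G$ a *Steiner $(1+\varepsilon)$-spanner* of $S$ if its vertices include $S$ and
$$
d_G(p,q)\le(1+\varepsilon)|p-q|\qquad\forall p,q\in S. \tag{1.1}
$$
Let $\Gamma$ be a Euclidean minimum spanning tree of $S$, regarded as a compact connected set of length $|\Gamma|$. The *lightness* of $G$ is $w(G)/|\Gamma|$, and its *sparsity* is $e(G)/n$.

**Problem L:** For fixed $d$, find the order in $\varepsilon$ of the least lightness that can be guaranteed for all $S$.

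**Problem LS:** Decide whether one network can have the optimal orders of both lightness and sparsity.

### 1.2 A brief overview of existing constructions

**Spanners without additional vertices.** For fixed $\varepsilon$, the greedy spanner has bounded sparsity and lightness [6, 14]. This fact underlies fast approximation schemes for the travelling salesman problem [17]. Le and Solomon [10] showed that the optimal sparsity has order $\varepsilon^{-(d-1)}$ and that the optimal lightness has order $\varepsilon^{-d}$, up to a logarithm.

**Steiner spanners.** Additional vertices reduce the sparsity to $\varepsilon^{-(d-1)/2}$, up to logarithms [10]. Bhore and Tóth [2] found, in every dimension, point sets for which each Steiner $(1+\varepsilon)$-spanner satisfies
$$
w(G)\ge c_d\,\varepsilon^{-d/2}|\Gamma|,\qquad e(G)\ge c_d\,\varepsilon^{-(d-1)/2}n. \tag{1.2}
$$
In the plane they matched the first bound, using directional spanners, a planar subdivision and the shallow-light trees of Solomon [18]. For $d\ge3$, the best upper bound on lightness known to us is $\varepsilon^{-(d+1)/2}$ times a power of $\log(1/\varepsilon)$, due to Le and Solomon [11, 12]. These works leave Problem L open for $d\ge3$ and Problem LS open for $d\ge2$.

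**Points of unit density.** Aldous and Lando [1] studied the least length per unit area of a planar network satisfying (1.1). For Poisson points they bounded it between the orders $\varepsilon^{-3/8}$ and $\varepsilon^{-3/4}$. For worst-case points they proved the upper bound $O(\varepsilon^{-5/4})$. They asked whether these quantities have a scaling exponent.

A related line of work approximates Euclidean distance by graphs on a lattice whose edge lengths need not be Euclidean; see [3, 4, 16]. In the present paper every edge has its Euclidean length.

### 1.3 Objectives

The finite neuron method of Xu [19] approximates functions by sums of neurons $(\omega\cdot x-b)_+^k$, on a grid that is not fixed in advance. Its analysis, which builds on [9, 13], has two steps. An excess of energy is first identified with a squared Sobolev error. The directions $\omega$ and the biases $b$ are then divided into strata, so that only the variance within each stratum contributes to the error.

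Our argument for networks has a similar outline. The excess length of a route is bounded by a squared $H^1$ error, so strata of directions with diameter $\theta\approx\sqrt\varepsilon$ suffice. In each stratum we stretch space by $1/\theta$ across the central direction. We then fit the stretched tree by graphs of finite neuron functions with $k=1$, whose biases are selected adaptively from nested dyadic strata.

The variance identity for these nested strata, together with the flatness theorem of Jones and Okikiolu, bounds the total length of the graphs at all scales by $O(|\Gamma|/\theta)$. There are about $\theta^{-(d-1)}$ strata of directions, so the total is $O(\theta^{-d}|\Gamma|)$. The remaining task is to connect the points of $S$ to the graphs at no greater cost, and for this we use successively coarser strata.

Theorem 5.1 solves Problems L and LS in every dimension. Theorem 5.2 shows that the exponent sought in [1] is $3/4$ in both cases.

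Several ideas are borrowed. Treating one narrow cone of directions at a time is standard, and is used for Steiner spanners in [2, 10]. Allowing wider angles on shorter edges is the principle of [18]. Our stopping rule is modelled on those of Jones [8] and of David and Semmes [7]. The close pairs of Section 2.3 are a version of the pair decomposition in [5].

Section 2 collects the basic tools. Section 3 constructs the curves, and Section 4 connects the points to them. Section 5 proves the two theorems, and Section 6 contains some discussion.

We write $A\lesssim B$ when $A\le CB$ with $C$ depending only on $d$. The Euclidean norm is $|\cdot|$ and the maximum norm is $\|\cdot\|$.

## 2 Preliminaries

### 2.1 Excess length and stratification of directions

Let $\gamma$ be a polygonal path of length $|\gamma|$, parametrized by arc length. For a unit vector $\omega$, define the *energy*
$$
E_\omega(\gamma)=\int|\gamma'(s)-\omega|^2\,ds .
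$$
It is additive under concatenation of paths.

**Lemma 2.1.** *If $\gamma$ goes from $p$ to $q$, then $E_\omega(\gamma)=2\big(|\gamma|-\omega\cdot(q-p)\big)$. Moreover, for any unit vector $\omega'$,*
$$
|\gamma|\le|p-q|+\tfrac12E_\omega(\gamma),\qquad E_\omega(\gamma)\le2E_{\omega'}(\gamma)+2|\omega-\omega'|^2|\gamma|. \tag{2.1}
$$

*Proof.* Integrating $|\gamma'-\omega|^2=2-2\,\omega\cdot\gamma'$ gives the identity, and hence the first inequality. The second follows from $|a+b|^2\le2|a|^2+2|b|^2$. ∎

Write points as $(t,x)\in\mathbb R\times\mathbb R^{d-1}$, and call $t$ the *time*. It suffices to serve the pairs with
$$
\|x_q-x_p\|\le t_q-t_p . \tag{2.2}
$$
Indeed, we may let each coordinate in turn be the time and take the union of the $d$ resulting networks.

Fix a power of two $M\ge\max(16,4d+4)$. One further lower bound on $M$, depending only on $d$, is imposed in Section 5.1. The symbols $C_d$ and $C_*$ denote constants that depend on $d$ but not on $M$.

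Let $c=c(d)\in(0,1)$ be small, and let $L$ be the least integer with $M^{-L}\le c\sqrt\varepsilon$. For $0\le i\le L$, divide $[-1,1]^{d-1}$ into congruent cubes of half-side $\theta=M^{-i}$. These cubes are the *strata*. The stratum with $i=0$ is the *coarsest*, and those with $i=L$ are the *finest*.

A stratum $F$ with centre $V$ and half-side $\theta$ determines the *$F$-coordinates* $(t,y)$, a direction $\omega_F$ and a number $\Lambda_F$:
$$
y=\frac{x-tV}{\theta},\qquad \omega_F=\frac{(1,V)}{|(1,V)|},\qquad \Lambda_F=\frac{|\Gamma|}{\theta}.
$$
In $F$-coordinates the set $\Gamma$ has length $\lesssim\Lambda_F$. Summing geometric series gives
$$
\sum_F1\lesssim\varepsilon^{-(d-1)/2},\qquad \sum_F\Lambda_F\lesssim\varepsilon^{-d/2}|\Gamma|. \tag{2.3}
$$

If $F$ is not the coarsest stratum, let $F'$ be its parent, with centre $V'$ and half-side $M\theta$. Its coordinates are
$$
y'=y/M+tu,\qquad u=\frac{V-V'}{M\theta},\qquad \|u\|\le1. \tag{2.4}
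$$
Passing from $F$ to $F'$ therefore multiplies the maximum norm of a vector by at most $2$, and passing back multiplies it by at most $2M$. Since $v\mapsto(1,v)/|(1,v)|$ is $1$-Lipschitz, we also have $|\omega_F-\omega_{F'}|\le\sqrt d\,M\theta$.

Whenever a stratum is fixed, distances and slopes are measured in the maximum norm of its coordinates. Lengths and energies of network paths are always measured in the original coordinates, and we write $E_F=E_{\omega_F}$.

The *duration* of an oriented segment is its increment $\Delta t$, and its *slope* is $\Delta y/\Delta t$. The segment is *$F$-admissible* if its duration is positive and its slope has norm at most $200$.

**Lemma 2.2.** *An $F$-admissible segment of duration $\tau$ has length at most $C_d\tau$ and energy $E_F\le C_d\theta^2\tau$.*

*Proof.* In the original coordinates its displacement is $\tau(1,V+\theta s)$ with $\|s\|\le200$. Its unit direction is within $\theta|s|$ of $\omega_F$. ∎

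For the coarsest stratum we shall use the following classical result.

**Theorem 2.3** ([6, 14]). *There is a network $H$ with vertex set $S$ such that $e(H)\lesssim n$, $w(H)\lesssim|\Gamma|$, and $d_H(p,q)\le2|p-q|$ for all $p,q\in S$.*

### 2.2 Flatness of a connected set

Fix a stratum $F$. A *cube of $F$* is a half-open dyadic cube $Q$ in $F$-coordinates. Denote its side by $\ell(Q)$, and the closure of its time projection by $I(Q)=[t^-(Q),t^+(Q)]$. Let $100Q$ be the concentric cube of side $100\,\ell(Q)$, and put
$$
\beta(Q)=\frac1{\ell(Q)}\ \inf_{\text{lines }\lambda}\ \sup_{z\in\Gamma\cap100Q}\operatorname{dist}(z,\lambda),
$$
with $\beta(Q)=0$ if the intersection is empty.

**Theorem 2.4** (Jones [8] for $d=2$, Okikiolu [15] for all $d$). *For a compact connected subset of $\mathbb R^d$, the sum $\sum_Q\beta(Q)^2\ell(Q)$ over all dyadic cubes is at most $C_d$ times the length of the set.*

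The usual statement has $3Q$ in place of $100Q$. It implies this version, because $100Q$ lies in the triple of the sixth dyadic ancestor of $Q$.

Set $\eta=M^{-3}/100$, and call $Q$ *flat* if $\beta(Q)<\eta$. Applying the theorem in $F$-coordinates, we obtain
$$
\sum_Q\beta(Q)^2\ell(Q)\lesssim\Lambda_F,\qquad \sum_{Q\text{ not flat}}\ell(Q)\lesssim\Lambda_F. \tag{2.5}
$$

### 2.3 Splitting cubes and close pairs

A cube is *splitting* if at least two of its $2^d$ children meet $S$. Two cubes $Q,Q'$ of $F$ with the same side $\ell$ form a *close pair* if some $p\in S\cap Q$ and $q\in S\cap Q'$ satisfy
$$
8\ell\le t_q-t_p<16\ell,\qquad \|y_q-y_p\|\le t_q-t_p. \tag{2.6}
$$

**Lemma 2.5.** *Each stratum has fewer than $n$ splitting cubes and $\lesssim n$ close pairs.*

*Proof.* The sets $S\cap Q$ with $Q$ splitting are distinct, have at least two elements, and are pairwise nested or disjoint. Hence there are fewer than $n$ of them.

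For each power of two $\ell$, choose a maximal subset $S_\ell\subset S$ with mutual distances greater than $\ell$, in such a way that $S_{2\ell}\subset S_\ell$. Points $p,q$ satisfying (2.6) lie within $\ell$ of points $a,b\in S_\ell$, and $6\ell\le\|a-b\|\le18\ell$. Thus one of $a,b$ lies in $S_\ell\setminus S_{32\ell}$, and we charge the close pair to it.

A given point lies in $S_\ell\setminus S_{32\ell}$ for at most five values of $\ell$. For each of them it is charged a bounded number of times. ∎

Finally, let $\delta>0$ be the least distance between two points of $S$, minimized over the coordinates of all strata. Fix a power of two $\ell_0\le\delta/M^3$. Every splitting cube has side at least $M^3\ell_0$, and every close pair has side at least $\ell_0$.

## 3 Finite neuron curves and approximation properties

In this section we construct, for each stratum, a family of Lipschitz graphs of total length $\lesssim\Lambda_F$. They follow $\Gamma$ wherever it is nearly straight and has small slope.

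### 3.1 Construction of the curves

Fix $F$. A *chord* is a segment $e$ with both endpoints in $\Gamma$ whose time projection is a closed dyadic interval $I(e)$. Write $\ell(e)$ for the length of this interval, and regard $e$ as the graph of an affine function $e(t)$ with slope $s(e)$.

The *deviation* of a point $(t,y)$ from a function $g$ is $\|y-g(t)\|$. Define
$$
N(e)=\{(t,y):t\in I(e),\ \|y-e(t)\|\le20\,\ell(e)\},\qquad
b(e)=\max_{(t,y)\in\Gamma\cap N(e)}\frac{\|y-e(t)\|}{\ell(e)} .
$$
The chord is *full* if $\Gamma\cap N(e)$ contains a point at every time of $I(e)$. Two chords over the same interval of length $\ell$ are *apart* if their left endpoints are at distance greater than $\ell$.

A full chord $e$ is *divisible* if
$$
\ell(e)>\ell_0,\qquad \|s(e)\|\le6,\qquad b(e)\le\tfrac12. \tag{3.1}
$$
In that case we choose a point of $\Gamma\cap N(e)$ over the midpoint of $I(e)$ and join it to both endpoints of $e$. The two new chords are the *children* of $e$.

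We now build a finite forest of chords. Let $\ell$ decrease through the powers of two, from a value exceeding the diameter of $\Gamma$ down to $\ell_0$. At level $\ell$, do the following.

1. Insert the children of the divisible chords of level $2\ell$.
2. As long as possible, insert as a new *root* a full chord of duration $\ell$ and slope of norm at most $3$ that is apart from all chords already inserted over its interval.

The second step terminates because $\Gamma$ is bounded. Chords of the forest that are not divisible are its *leaves*.

**Lemma 3.1.** *Every chord of the forest is full and has slope of norm at most $7$. Distinct chords of the forest over the same interval are apart. If $e'$ is a child of $e$, then every point of $\Gamma\cap N(e)$ over $I(e')$ deviates from $e'$ by at most $2\ell(e')$.*

*Proof.* Let $e$ be divisible, with duration $\ell$. A child differs from $e$ by at most $\ell/2$ in value and by at most $1$ in slope. Together with $b(e)\le1/2$, this proves the last assertion, the slope bound and the fullness of the child.

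For apartness, argue by induction on the level. Only children of two distinct divisible chords $e,\tilde e$ over the same interval need to be considered. The left endpoint of $\tilde e$ lies in $\Gamma$ and deviates from $e$ by more than $\ell$. Since $b(e)\le1/2$, it lies outside $N(e)$. So the two left endpoints are at distance greater than $20\ell$.

The $y$-coordinate of each chosen middle point is within $7\ell/2$ of that of the corresponding left endpoint. Hence the middle points are at distance greater than $13\ell$. ∎

The leaves of a tree $T$ of the forest form the graph of a continuous piecewise linear function $c_T$ over the interval of its root. Extend $c_T$ by constants to all of $\mathbb R$. Then
$$
c_T(t)=a_0+\sum_j a_j\,(t-t_j)_+,\qquad a_j\in\mathbb R^{d-1},
$$
is a vector-valued finite neuron function with dyadic biases $t_j$. It is $7$-Lipschitz, and its graph contains the endpoints of every chord of $T$. We call this graph the *curve* of $T$.

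### 3.2 The variance identity and the total length

**Lemma 3.2.** *Summing over the whole forest, we have $\sum_e b(e)^2\ell(e)\lesssim\Lambda_F$.*

*Proof.* Let $e$ have left endpoint $z_0$, right endpoint $z_1$ and duration $\ell$. Let $Q_e$ be the cube of side $\ell$ containing $z_0$. By Lemma 3.1, the map $e\mapsto Q_e$ is injective and $N(e)\subset100Q_e$. In view of (2.5), it suffices to show that $b(e)\lesssim\beta(Q_e)$.

Suppose that $\Gamma\cap100Q_e$ lies within $\rho\ell$ of a line. If $\rho\ge1/4$, then $b(e)\le20\le80\rho$.

Otherwise take $z\in\Gamma\cap N(e)$, and let $\bar z,\bar z_0,\bar z_1$ be nearest points on the line to $z,z_0,z_1$. Since $\|\bar z_1-\bar z_0\|\ge\ell/2$, we have $\bar z=\bar z_0+\mu(\bar z_1-\bar z_0)$ with $|\mu|\lesssim1$. Thus $z$ is within $O(\rho\ell)$ of $z_0+\mu(z_1-z_0)$. As $\|s(e)\|\le7$, the deviation of $z$ from $e$ is also $O(\rho\ell)$. ∎

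The intervals of a tree are nested strata of the root interval, and $s(e)$ is the mean of $c_T'$ over $I(e)$. The variance of $c_T'$ can therefore be decomposed stratum by stratum.

**Lemma 3.3.** *Let $T$ be a tree with root $r$. For a divisible chord $e$, write the slopes of its children as $s(e)\pm h(e)$. Then $\|h(e)\|\le2b(e)$, and*
$$
\sum_{f\text{ leaf of }T}\ell(f)\,|s(f)-s(r)|^2=\sum_{e\in T\text{ divisible}}\ell(e)\,|h(e)|^2. \tag{3.2}
$$

*Proof.* The middle point deviates from $e$ by at most $b(e)\ell(e)$, which gives the bound on $h(e)$. By the parallelogram law,
$$
\sum_\pm\frac{\ell(e)}2\,|s(e)\pm h(e)-s(r)|^2=\ell(e)|s(e)-s(r)|^2+\ell(e)|h(e)|^2 .
$$
Summing over the divisible chords of $T$ gives (3.2). ∎

Call a chord $e\in T$ *marginal* if, among the $20$ dyadic intervals of length $\ell(e)$ on each side of $I(e)$, at least one is not the interval of a chord of $T$.

**Theorem 3.4.** *For every stratum $F$,*
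$$
\sum_{r\text{ root}}\ell(r)=\sum_{f\text{ leaf}}\ell(f)\lesssim\Lambda_F,\qquad \sum_{e\text{ marginal}}\ell(e)\lesssim\Lambda_F .
$$

*Proof.* The equality holds because the leaves of each tree tile its root interval. Every leaf violates one of the three conditions in (3.1).

- The leaves with $b(f)>1/2$ have total duration $\lesssim\Lambda_F$ by Lemma 3.2.
- A leaf with $\|s(f)\|>6$ satisfies $|s(f)-s(r)|>3$, where $r$ is its root. Such leaves have total duration $\lesssim\Lambda_F$ by Lemmas 3.3 and 3.2.
- The left endpoints of the chords of duration $\ell_0$ have mutual distances at least $\ell_0$. The balls of radius $\ell_0/3$ around them are disjoint. Each contains a part of $\Gamma$ of length at least $\ell_0/3$ in $F$-coordinates, since $\Gamma$ is connected and has diameter at least $\ell_0$. These leaves also have total duration $\lesssim\Lambda_F$.

Now let $e\in T$ be marginal. The missing interval lies either outside the root interval or inside the interval of a longer leaf of $T$. In both cases $T$ has a root or leaf $g$ with $\ell(g)\ge\ell(e)$ such that an endpoint of $I(g)$ is within $20\,\ell(e)$ of $I(e)$.

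For given $g$ and given $\ell\le\ell(g)$, there are boundedly many such $e\in T$ of duration $\ell$. Summing first over $\ell$ and then over $g$ proves the second estimate. ∎

### 3.3 Cubes threaded by the curves

A chord $e$ of the forest *threads* a cube $Q$ if $I(e)=I(Q)$ and $Q\subset N(e)$. A chord threads boundedly many cubes. By Lemma 3.1, a cube is threaded by boundedly many chords.

**Lemma 3.5.**

1. *If a divisible chord $e$ threads $Q$, then every child of $Q$ that meets $\Gamma$ is threaded by a child of $e$.*

*In the next two statements, $I$ is a dyadic interval of length $\ell\ge\ell_0$, and $g$ is an affine function with slope of norm at most $2$.*

2. *Suppose that at every time of $I$ some point of $\Gamma$ deviates from $g$ by at most $\ell/2$. Then the forest has a chord over $I$ whose left endpoint deviates from $g$ by at most $3\ell/2$.*
3. *A chord of the forest over $I$ with such a left endpoint threads every cube over $I$ that contains a point deviating from $g$ by at most $\ell/2$.*

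*Proof.* (1) Let $R$ be such a child, of side $\ell'$, and let $e'$ be the child chord over $I(R)$. By Lemma 3.1, one point of $R$ deviates from $e'$ by at most $2\ell'$. Hence all points of $R$ deviate by at most $(2+1+7)\ell'$.

(2) Join two of the given points, taken at the two ends of $I$. The resulting chord is full and has slope of norm at most $3$. By maximality in the choice of roots, some chord of the forest over $I$ is not apart from it.

(3) The chord differs from $g$ by at most $(3/2+7+2)\ell$ on $I$. Points of the cube deviate from $g$ by at most $(1/2+1+2)\ell$. The sum is less than $20\ell$. ∎

The next lemma is the source of a geometric decay from one level of strata to the next. Suppose that $F$ has parent $F'$. For a splitting cube $Q$ of $F$, let
$$
\mathcal C(Q)=\{\text{cubes of }F'\text{ with side }\ell(Q)/M^3\text{ that meet }S\cap Q\}.
$$
By (2.4), this family has at most $(2M^3+1)^d$ members.

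**Lemma 3.6.** *If $Q$ is flat and splitting, then at most $C_*M^2$ members of $\mathcal C(Q)$ are not threaded in the forest of $F'$.*

*Proof.* Put $X=S\cap Q$, $\ell=\ell(Q)$ and $\ell'=\ell/M^3\ge\ell_0$. The set $\Gamma\cap100Q$ lies within $\ell'/100$ of a line in $F$-coordinates, and hence within $\ell'/50$ of it in $F'$-coordinates.

Let $(a,v)$ be the direction of this line in $F$-coordinates, with $\max(|a|,\|v\|)=1$. By (2.4), its direction in $F'$-coordinates is $(a,v/M+au)$.

Suppose first that $|a|\le1/M$. The latter vector then has norm at most $2/M$. The points of the line nearest to $X$ lie in a parameter interval of length $2\ell$. So in $F'$-coordinates $X$ lies within $\ell'/50$ of a segment of diameter at most $4\ell/M=4M^2\ell'$. In this case the whole family $\mathcal C(Q)$ has at most $C_dM^2$ members.

Suppose next that $|a|>1/M$. In $F'$-coordinates the line is the graph of an affine function $g$ with slope of norm at most $2$, and
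$$
\Gamma\cap100Q\subset U:=\{(t,y'):\|y'-g(t)\|\le\ell'/10\}.
$$
Let $t_1$ and $t_2$ be the least and greatest times of points of $X$. The part of $U$ over $[t_1,t_2]$ is within $\ell'/5$ of a segment joining two such extreme points. In $F$-coordinates it is therefore within $\ell$ of $Q$, and it lies in the interior of $100Q$.

Call a time *missed* if $\Gamma\cap U$ has no point at that time. No time of a point of $X$ is missed. Suppose that two missed times $\sigma<\sigma'$ in $[t_1,t_2]$ had a point of $X$ between them. Then
$$
\Gamma\cap U\cap\{\sigma\le t\le\sigma'\}
$$
would be nonempty and closed. It would also be open in $\Gamma$, because its points have times in $(\sigma,\sigma')$ and lie in the interior of $100Q$. It would omit the points of $X$ at time $t_1$. This contradicts the connectedness of $\Gamma$.

Thus the missed times in $[t_1,t_2]$, if any, lie in a single gap $(t_3,t_4)$ between consecutive times of $X$. For $R\in\mathcal C(Q)$, the interval $I(R)$ contains a time of $X$. If it contains none of $t_1,\dots,t_4$, then it contains no missed time, and $R$ is threaded by Lemma 3.5(2) and (3).

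There remain at most eight intervals. Over each of them, at most $C_d$ cubes of side $\ell'$ meet $U$. ∎

Call a close pair $(Q,Q')$ *aligned* if $Q$ and $Q'$ are threaded by chords of the same tree.

**Lemma 3.7.** *The close pairs of $F$ that are not aligned satisfy $\sum\ell(Q)\lesssim\Lambda_F$.*

*Proof.* Each cube belongs to boundedly many close pairs. By (2.5), we may therefore assume that $Q$ is flat.

Take $p,q,\ell$ as in (2.6). The approximating line passes within $\eta\ell$ of $p$ and $q$, so it is the graph of an affine function $g$ with slope of norm at most $5/4$. All points of $\Gamma\cap100Q$ lie in the tube $U$ of deviation at most $\ell/10$ from $g$.

Points with $|t-t_p|\le25\ell$ and deviation at most $10\ell$ belong to $100Q$. Hence
$$
(t,y)\in\Gamma,\quad|t-t_p|\le25\ell,\quad\|y-g(t)\|\le10\ell\quad\Longrightarrow\quad(t,y)\in U. \tag{3.3}
$$

Follow a path in $\Gamma$ from $p$ towards $q$ until $|t-t_p|$ first equals $3\ell$. By continuity and (3.3), this part of the path stays in $U$. It crosses a dyadic interval $J$ of length $\ell$. By Lemma 3.5(2) and (3.3), the forest has a chord $e$ over $J$ whose left endpoint lies in $U$.

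Suppose that $e$ is not marginal. Then its tree has chords over the $41$ consecutive intervals centred at $J$. These intervals include $I(Q)$ and $I(Q')$, and they stay within $25\ell$ of $t_p$. The chords form a polygonal path with vertices in $\Gamma$.

From one vertex to the next, the deviation from $g$ changes by at most $(7+5/4)\ell$. Repeated use of (3.3) shows that all the vertices lie in $U$. By Lemma 3.5(3), the pair is aligned.

Consequently, a pair that is not aligned has a marginal chord of duration $\ell$ within distance $O(\ell)$ of $Q$. Each marginal chord arises in this way from boundedly many pairs, and Theorem 3.4 completes the proof. ∎

## 4 Access paths across the strata

We now connect the points of a cube to a single vertex placed slightly later in time. Let $Q$ be a cube of $F$ that meets $S$, and put $\ell=\ell(Q)$. A vertex $z$ of the network is an *exit* of $Q$ if the following hold, with a constant $K=K(d)$ fixed below.

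**(E1)** We have $t^-(Q)\le t_z\le t^+(Q)+\ell$, and $z$ is within $40\ell$ of every point of $Q$.

**(E2)** Every $p\in S\cap Q$ is joined to $z$ by a path $\gamma$ with $|\gamma|\le K\ell$ and $E_F(\gamma)\le K\theta^2\ell$.

If $Q^*\subset Q$ is a dyadic subcube containing $S\cap Q$, then an exit of $Q^*$ is also an exit of $Q$.

### 4.1 Two recursive procedures

The network starts as the graph $H$ of Theorem 2.3. The procedures below add edges and *mark* points on the curves. When all procedures have finished, consecutive marked points of each curve are joined by straight edges. These *curve edges* have slopes of norm at most $7$, and they let us travel from any marked point to any later marked point of the same curve. Unmarked corners of a curve do not become vertices.

All arbitrary choices are fixed once. A repeated call returns its previous result, and no vertex or edge is inserted twice.

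**Procedure $\mathrm{Ride}(Q,e)$.** Here $Q$ meets $S$ and is threaded by a chord $e$ of a tree $T$.

Mark the point $z$ of the curve of $T$ at time $t^+(Q)+\ell(Q)$. Then descend from $(Q,e)$ as follows. While the cube is not splitting and the chord is not a leaf, pass to the unique child cube that meets $S$ and to the child chord that threads it, given by Lemma 3.5(1). Let $(R,f)$ be the pair at which this stops.

- **(a)** If $f$ is a leaf, mark the point of the curve at time $t^+(R)+\ell(R)$. Join it by a *leaf edge* to $\mathrm{Exit}(R')$ for every child $R'$ of $R$ that meets $S$.
- **(b)** If $f$ is not a leaf, then $R$ is splitting. Call $\mathrm{Ride}(R',f')$ for every child $R'$ that meets $S$, where $f'$ is the child of $f$ that threads it.

Return $z$.

**Procedure $\mathrm{Exit}(Q)$.** Here $Q$ is any cube that meets $S$.

If the stratum is the coarsest, or if $S\cap Q$ is a single point, return a point of $S\cap Q$. Otherwise let $P$ be the smallest dyadic cube containing $S\cap Q$. This cube is splitting.

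- **(c)** If some chord $e$ threads $P$, return $\mathrm{Ride}(P,e)$.
- **(d)** Otherwise call $P$ a *relay*. Create the vertex $z$ that has time $t^+(P)+\ell(P)$ and the same $y$-coordinate as the centre of $P$. For each $R\in\mathcal C(P)$, join $z$ by a *relay edge* to $\mathrm{Ride}(R,e)$ if some chord $e$ threads $R$, and to $\mathrm{Exit}(R)$ if none does. Return $z$.

The calls in (d) take place in the parent stratum. Within a stratum, the cube becomes smaller after at most two nested calls, and no chord has duration below $\ell_0$. Cubes of side at most $\ell_0$ contain at most one point of $S$. Hence the recursion terminates.

### 4.2 Energy estimates

**Lemma 4.1.** *For a suitable $K=K(d)$, both $\mathrm{Ride}(Q,e)$ and $\mathrm{Exit}(Q)$ return an exit of $Q$. A leaf edge at $f$ is admissible and has duration at most $2\ell(f)$. A relay edge at $P$ is admissible for the stratum of $P$ and has duration at most $3\ell(P)$.*

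*Proof.* We use induction on the depth of the recursion. The case of a single point is trivial. In the coarsest stratum, $\theta=1$ and the coordinates are the original ones. There $H$ provides paths of length at most $2\sqrt d\,\ell(Q)$, and the energy of any path is at most four times its length.

Consider $\mathrm{Ride}(Q,e)$, and put $\ell=\ell(Q)$. Every point of $Q$ is within $27\ell$ of the right endpoint of $e$, which lies on the curve. It is therefore within $34\ell$ of $z$, and (E1) holds.

In case (a), property (E1) for $R'$ shows that the leaf edge has duration between $\ell(R)/2$ and $2\ell(R)$. Its endpoints are within $20\,\ell(R)$ and $34\,\ell(R)$, respectively, of a point of $R'$. Its slope thus has norm at most $108$, so it is admissible.

In both (a) and (b), a point $p\in S\cap Q$ first reaches an exit of a cube $R'$ of side at most $\ell/2$. From there it reaches $z$ along admissible edges of total duration at most $2\ell$. By Lemma 2.2, the whole path satisfies
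$$
|\gamma|\le(K/2+C_d)\,\ell,\qquad E_F(\gamma)\le(K/2+C_d)\,\theta^2\ell. \tag{4.1}
$$
This gives (E2) when $K\ge2C_d$. Case (c) follows at once.

Finally consider (d), and put $\ell=\ell(P)$. Property (E1) is clear. Let $p\in S\cap P$ lie in $R\in\mathcal C(P)$. The exit of $R$ is within $40\ell/M^3$ of $p$ in $F'$-coordinates, and hence within $80\ell/M^2\le\ell/2$ of $p$ in $F$-coordinates. The relay edge therefore has duration between $\ell/2$ and $5\ell/2$, and slope of norm at most $2$.

By induction, the path $\gamma_0$ from $p$ to the exit of $R$ satisfies
$$
|\gamma_0|\le K\ell/M^3,\qquad E_{F'}(\gamma_0)\le K(M\theta)^2\ell/M^3 .
$$
Using (2.1) and $M\ge4d+4$, we get
$$
E_F(\gamma_0)\le\frac{2+2d}{M}\,K\theta^2\ell\le\frac K2\,\theta^2\ell .
$$
Appending the relay edge gives (4.1) again. ∎

An *entry* of $Q$ is defined in the same way with time reversed. Its time lies in $[t^-(Q)-\ell,\ t^+(Q)]$, and the paths in (E2) lead from it to the points of $S\cap Q$. Entries are produced by the mirrored procedures, in which $t^++\ell$ is replaced by $t^--\ell$ throughout. These use the same cubes, forests and curves, and Lemma 4.1 holds for them with the same proof.

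## 5 The networks and their estimates

### 5.1 Arbitrary point sets

For every finest stratum and each of its close pairs $(Q,Q')$, do the following.

- If the pair is aligned, through chords $e,e'$ of one tree, call $\mathrm{Ride}(Q,e)$ and the mirrored procedure for $(Q',e')$.
- If it is not aligned, call $\mathrm{Exit}(Q)$ and the mirrored procedure for $Q'$. Join the two returned vertices by a *pair edge*.

Then insert the curve edges. Let $G$ be the union of the resulting networks over the $d$ choices of the time coordinate.

**Theorem 5.1.** *For every $d\ge2$, every set $S$ of $n\ge2$ points in $\mathbb R^d$ and every $0<\varepsilon\le1$, the network $G$ is a Steiner $(1+\varepsilon)$-spanner of $S$, and*
$$
e(G)\lesssim\varepsilon^{-(d-1)/2}\,n,\qquad w(G)\lesssim\varepsilon^{-d/2}\,|\Gamma|. \tag{5.1}
$$

*Proof.* Fix the time coordinate.

*Stretch.* Let $p\ne q$ satisfy (2.2), and let $F$ be a finest stratum containing $(x_q-x_p)/(t_q-t_p)$. Then (2.6) holds for a suitable power of two $\ell$. So the cubes $Q\ni p$ and $Q'\ni q$ of side $\ell$ form a close pair.

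By (E1), the entry of $Q'$ is later than the exit of $Q$ by an amount between $4\ell$ and $18\ell$. If the pair is aligned, curve edges join them. If not, a pair edge joins them, and its slope has norm at most $(40+16+40)/4$. In both cases the connecting edges are admissible.

By Lemmas 2.2 and 4.1, there is a path $\gamma$ from $p$ to $q$ with
$$
E_F(\gamma)\lesssim\theta^2\ell\le c^2\varepsilon\,|p-q|,
$$
where the implied constant does not depend on $c$. For small enough $c$, inequality (2.1) gives (1.1).

*Number of edges.* We count the procedures for exits; the mirrored ones are counted identically. Every call of $\mathrm{Ride}$ comes from an aligned pair, or from step (b), (c) or (d) at a splitting cube. Each close pair and each splitting cube gives rise to boundedly many distinct calls. For (b), this uses the fact that a cube is threaded by boundedly many chords.

Apart from its recursive calls, each call of $\mathrm{Ride}$ creates at most two marks and $2^d$ edges. There are no more curve edges than marks. Each relay is a splitting cube and creates boundedly many edges, and each close pair creates at most one pair edge. Lemma 2.5, Theorem 2.3 and (2.3) now give the bound on $e(G)$.

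*Weight.* We have $w(H)\lesssim|\Gamma|$. Every other edge is admissible for some stratum, so by Lemma 2.2 it suffices to add up durations. Three kinds of edges are bounded directly.

- The marks on the curve of a tree with root $r$ have times within $\ell(r)$ of $I(r)$. Its curve edges therefore have total duration at most $3\ell(r)$.
- A leaf $f$ threads boundedly many cubes. It therefore carries boundedly many leaf edges, each of duration at most $2\ell(f)$.
- A pair edge has duration at most $18\,\ell(Q)$ and belongs to a pair that is not aligned.

By Theorem 3.4 and Lemma 3.7, these edges have total duration $\lesssim\sum_F\Lambda_F$.

It remains to bound the relay edges. Let $W$ be the sum of $\ell(P)$ over all relays that occur, in all strata. This sum is finite, and the relay edges have total duration $\lesssim W$.

Each relay $P$ is determined by a call $\mathrm{Exit}(Q)$, or its mirror, with $\ell(P)\le\ell(Q)$. Such a call has one of four origins.

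1. It comes from step (a) at a leaf. The sides of these cubes $Q$ sum to $\lesssim\sum_F\Lambda_F$, by Theorem 3.4.
2. It comes from a pair that is not aligned. The same bound holds by Lemma 3.7.
3. The cube $Q$ belongs to $\mathcal C(P_1)$ for a relay $P_1$ that is not flat. The same bound holds by (2.5).
4. The cube $Q$ is an unthreaded member of $\mathcal C(P_1)$ for a flat relay $P_1$. By Lemma 3.6, for fixed $P_1$ these sides sum to at most $C_*M^2\,\ell(P_1)/M^3$.

Consequently
$$
W\le C(d,M)\sum_F\Lambda_F+\frac{C_*}{M}\,W .
$$
Since $C_*$ does not depend on $M$, we may require $M\ge2C_*$. Then $W\lesssim\sum_F\Lambda_F$, and (2.3) gives the bound on $w(G)$. ∎

Together with the lower bounds (1.2), Theorem 5.1 solves Problems L and LS.

### 5.2 Point sets of unit density

When the weight is compared with the number of points in a region of given volume, a smaller exponent appears. The lower bound below adapts the count of nearly parallel edges in thin regions used in [2, 10].

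**Theorem 5.2.** *Let $\kappa=(d^2-1)/(2d)$, and let $\Omega\subset\mathbb R^d$ be a cube of volume $n$.*

1. *Every set of $n$ points in $\Omega$ has a Steiner $(1+\varepsilon)$-spanner of weight $\lesssim\varepsilon^{-\kappa}n$.*
2. *Let $S$ be a Poisson process of intensity one in $\Omega$, with $n\ge n_0(d,\varepsilon)$. For any choice of a Steiner $(1+\varepsilon)$-spanner of $S$, the expected length of its part inside $\Omega$ is $\gtrsim\varepsilon^{-\kappa}n$.*

*Proof.* (1) Let $\theta=M^{-L}$, and let $D$ be a power of two comparable to $\theta^{-(d-1)/d}$. Then $\theta^{-(d-1)}D$ is comparable to $\varepsilon^{-\kappa}$.

Delete from the network of Theorem 5.1 all edges longer than $16\sqrt d\,D$. The remainder still serves all pairs at distance at most $8\sqrt d\,D$. By the edge bound in (5.1), its weight is $\lesssim n\theta^{-(d-1)}D$.

Any other pair satisfying (2.2) has $t_q-t_p\ge8D$. To serve these pairs, fix a finest stratum and consider its cubes that meet $S$ and have side $D\le\ell\le\operatorname{diam}\Omega$. Give each such cube an upper vertex at time $t^++\ell$ and a lower vertex at time $t^--\ell$, both with the $y$-coordinate of its centre. Add the following edges.

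- Join each point of $S$ to both vertices of its cube of side $D$.
- Join the upper vertices of each child and its parent, and likewise the lower vertices.
- For each close pair $(Q,Q')$ among these cubes, join the upper vertex of $Q$ to the lower vertex of $Q'$.

These edges are admissible, and their durations are comparable to the sides of the cubes involved. A pair as in (2.6) is thus joined by a path of energy $\lesssim\theta^2\ell$. This gives (1.1) for small $c$.

In the original coordinates, a cube of side $\ell$ has volume $\theta^{d-1}\ell^d$ and diameter $\lesssim\ell$. Hence $\lesssim n\theta^{-(d-1)}\ell^{-d}$ such cubes meet $\Omega$. The weight added for one stratum is
$$
\lesssim nD+\sum_{\ell\ge D}n\,\theta^{-(d-1)}\ell^{1-d}\lesssim nD ,
$$
where the sum runs over powers of two. There are $\theta^{-(d-1)}$ finest strata for each time coordinate, which proves (1).

(2) Now put $\theta=\sqrt\varepsilon$ and $D=\theta^{-(d-1)/d}$. Choose $\gtrsim\theta^{-(d-1)}$ unit vectors $\omega_j$ with $|\omega_i\pm\omega_j|>4\theta$ for $i\ne j$.

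For each $j$, pack into $\Omega$ disjoint cylinders with axis parallel to $\omega_j$, length $10D$ and radius $10\theta D$. Their volume depends only on $d$, so for large $n$ we can pack $\gtrsim n$ of them.

In each cylinder take two coaxial cylinders of radius $\theta D/10$, occupying the axial intervals $[-3D/2,-D/2]$ and $[D/2,3D/2]$ about the centre. With probability $\gtrsim1$, they contain points $p$ and $q$ of $S$, respectively. In that event $D\le|p-q|\le3.1D$, and the direction of $q-p$ is within $\theta/5$ of $\omega_j$.

By Lemma 2.1, a shortest route $\gamma$ from $p$ to $q$ satisfies
$$
E_{\omega_j}(\gamma)\le3\theta^2|p-q| .
$$
By the Cauchy–Schwarz inequality, its displacement from $p$ across $\omega_j$ never exceeds $(|\gamma|E_{\omega_j}(\gamma))^{1/2}<8\theta D$. Each of its points is also within $3.1D$ of $p$ or $q$. Hence $\gamma$ stays in the large cylinder.

By Chebyshev's inequality, a part of $\gamma$ of length at least $D/4$ has tangent within $2\theta$ of $\omega_j$. For the same $j$, such parts lie in disjoint cylinders. For different $j$, they lie on edges with different directions. Their expected total length is $\gtrsim\theta^{-(d-1)}nD=\varepsilon^{-\kappa}n$. ∎

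For $d=2$ we have $\kappa=3/4$. The proof of (2) uses only routes inside $\Omega$. It therefore also bounds the mean length per unit area of the stationary networks considered in [1].

## 6 Summary and discussions

We have constructed Steiner spanners with the optimal orders of both lightness and sparsity in every fixed dimension. We have also determined the optimal order of the weight for points of unit density.

### 6.1 The two stratifications

The stratification of directions determines the exponents. There are about $\varepsilon^{-(d-1)/2}$ strata, and on average each accounts for $O(n)$ edges and weight $O(\varepsilon^{-1/2}|\Gamma|)$.

The stratification of biases removes the dependence on the number of length scales in $S$. A curve is abandoned when the set stops being flat or when the slope has changed by a fixed amount. Identity (3.2) charges the second event to the same square sum as the first.

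### 6.2 On the sharpness of the estimates

By (1.2), neither power of $\varepsilon$ in (5.1) can be improved. The two parts of Theorem 5.2 match as well. The constants depend on $d$, both through Theorem 2.4 and through the counting of cubes, and we have not tried to optimize them. Our estimates are therefore not informative when $d$ grows with $n$.

### 6.3 Computation and crossings

The construction is finite and deterministic, but we claim no bound on its running time. The forests may be much larger than the final network, since only their marked points are retained. It would be useful to find these points directly, in time $O(n\log n)$ for fixed $d$ and $\varepsilon$.

In the plane, the edges of our network may cross. Making each crossing a vertex preserves the weight and the stretch bound, but may increase the number of edges. Theorem 5.1 gives no sparsity bound for networks without crossings.
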